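\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\X}{\mathcal X}\newcommand{\cN}{\mathcal N}\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}\newcommand{\cS}{\mathcal S}
\newcommand{\bt}{\mathbf t}\newcommand{\bw}{\mathbf w}\newcommand{\bi}{\mathbf i}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}\newcommand{\fw}{\mathfrak w}
\newcommand{\eps}{\varepsilon}\newcommand{\tm}{\lfloor\bt\rfloor}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}

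\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Khintchine--Schmidt for self-affine measures]{Effective equidistribution and the
Khintchine--Schmidt theorem for self-affine measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the theorems of Khintchine and Schmidt, and the divergence half of Gallagher's
theorem, for every self-affine measure on $\R^m$ that is not carried by a hyperplane. For all
self-similar measures, and whenever the linear parts act irreducibly, we also obtain the
weighted theorems for all balanced approximating functions. These results follow from
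exponential equidistribution of diagonal translates of the measure in the space of lattices.
In the self-similar case this holds along every sequence drifting away from the walls, which
gives the effective theorem asked for by Khalil, Luethi and Weiss. The main new idea is that
two continuations of one past differ by a transvection, so that a flattening lemma can be
applied on a flag variety.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $m\geq2$. Given non-increasing functions $\psi_1,\ldots,\psi_m:(0,\infty)\to(0,1)$, put
$\Psi=(\psi_1,\ldots,\psi_m)$ and $\psi=\psi_1\cdots\psi_m$. For $\theta\in\R^m$ let
$\cN_T(\theta,\Psi)$ count the solutions of
\[
 |p_i+q\theta_i|\leq\psi_i(q)\quad(1\leq i\leq m),\qquad (p,q)\in\Z^m\times\N,\quad q\leq T .
\]
By the theorems of Khintchine and Schmidt~\cite{S60}, for Lebesgue almost every $\theta$ this
count is bounded if $\sum\psi(q)$ converges, and is asymptotic to $2^m\sum_{q\leq T}\psi(q)$
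otherwise. Questions of Mahler~\cite{Mahler} and of Kleinbock, Lindenstrauss and
Weiss~\cite{KLW} ask which fractal measures behave in the same way.

For self-similar measures and equal $\psi_i$, the problem was solved by B\'enard, He and
Zhang~\cite{BHZ1,BHZ2}, following work of Simmons and Weiss~\cite{SW} and of Khalil and
Luethi~\cite{KL}. Shao~\cite{Shao} extended their result to images of such measures under local
diffeomorphisms. Aggarwal and Gorodnik~\cite{AG} proved a weighted theorem for products of
self-similar measures on the line with a common contraction ratio, assuming that $\Psi$ is
balanced and proportional. Zhang~\cite{Zhang} then treated arbitrary products of such measures.
For fractals that are not products there are qualitative results on weighted flows. Prohaska,
Sert and Shi~\cite{PSS} consider self-affine measures adapted to the weight. Khalil, Luethi and
Weiss~\cite{KLuW} prove equidistribution for rational self-similar carpets and ask for a rate.
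See also~\cite{CY} for multiplicative approximation on missing-digit sets, and~\cite{BDY} for
the weighted theory on manifolds.

Here we dispense with both self-similarity and the product structure. We prove exponential
equidistribution for general self-affine measures (Theorem~\ref{thm:equi}) and derive the
counting theorem from it (Theorem~\ref{thm:count}).

The arguments of \cite{BHZ2,AG,Zhang} cut the measure into pieces that still look
$m$-dimensional after the diagonal element has enlarged them to unit size. In general the
enlarged cylinders collapse onto a subspace of some dimension $k\leq m$. For the Sierpi\'nski
triangle with unequal weights, and for a Bedford--McMullen carpet with equal weights, they
collapse onto a line. The resulting random walk takes place in a subgroup $\SL_{k+1}(\R)$,
which for $k<m$ has a non-compact centraliser and proper closed orbits. Moreover, its steps
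depend on the whole past.

We therefore use neither the theorem of \cite{BHZ2} nor its bootstrap. Attach to each point of
the walk the flag that records its future itinerary. A pigeonhole argument finds a time at
which this flag is nearly independent of the past. Changing the future letters moves the flag by
a transvection determined by the past. Hence the law of the flag is nearly preserved by a
family of products of transvections. This family avoids all proper subgroups, so flattening
forces the flag to have almost full dimension. A convexity inequality then carries the entropy
gained to the time we are interested in.

The comparison of different futures is in the spirit of the drift argument of Benoist and
Quint~\cite{BQ}. Flattening goes back to Bourgain and Gamburd~\cite{BG} and was used on the
projective line in~\cite{BY}. The convexity inequality is an entropy form of the subcritical
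multislicing of B\'enard and He~\cite{BH1,BH2}. The last step, from high dimension to
equidistribution, follows~\cite{BHZ1}.

\medskip

Section~\ref{sec:prelim} collects the tools, and Section~\ref{sec:nondiv} shows that translates
avoid the cusp and algebraic hypersurfaces. Theorem~\ref{thm:equi} is proved by contradiction
in Sections~\ref{sec:window}--\ref{sec:prop}. The Diophantine statements are deduced in
Sections~\ref{sec:BC} and~\ref{sec:count}.

\begin{defn}\label{def:sa}
Let $\phi_e(\theta)=A_e\theta+b_e$, $e\in\mathcal E$, be finitely many invertible affine
contractions of $\R^m$, and let $(\lambda_e)$ be a positive probability vector. The probability
measure $\nu=\sum_e\lambda_e(\phi_e)_*\nu$ is called \emph{self-affine}, and
\emph{self-similar} if all $\phi_e$ are similarities. It is \emph{non-degenerate} if its
support $K$ lies in no affine hyperplane.
\end{defn}

\begin{defn}\label{def:res}
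Let $\chi_i>0$ be the almost sure exponential rate of decay of the $i$-th row of
$A_{\omega_1}\cdots A_{\omega_N}$, where the $\omega_j$ are independent with law $(\lambda_e)$.
A \emph{weight} is a vector $\bw\in(0,1)^m$ with sum $1$. It is \emph{resonant} if
$\max_i(1+w_i)/\chi_i$ is attained at two indices $i,j$ with $\chi_i\neq\chi_j$. We call $\Psi$
\emph{admissible} if the weights
\[
 \bw(a)=\bigl(\log\psi_i(a)/\log\psi(a)\bigr)_{i=1}^m
\]
stay in a compact set of non-resonant weights for all large $a$.
\end{defn}

\begin{rem}\label{rem:res}
The resonant weights form a closed subset of a finite union of hyperplanes, and
$(1/m,\ldots,1/m)$ is never resonant. If $\nu$ is self-similar, or if the $A_e$ have no common
invariant proper non-zero subspace, then all $\chi_i$ agree (Lemma~\ref{lem:LD}) and no weight
is resonant. In that case every $\Psi$ that is \emph{balanced} in the sense of~\cite{AG},
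meaning $\psi_i\leq\psi^\alpha$ for all $i$ and some $\alpha>0$, is admissible.
\end{rem}

\begin{exm}
Every balanced $\Psi$ is admissible for the Sierpi\'nski triangle and carpet and for the Koch
curve. Every $\Psi$ with $\psi_1=\cdots=\psi_m$ is admissible for all self-affine measures,
among them those on Bedford--McMullen and Bara\'nski carpets. Overlaps and arbitrarily small
dimension are allowed.
\end{exm}

Our Diophantine results are as follows.

\begin{thm}\label{thm:count}
Let $\nu$ be a non-degenerate self-affine measure on $\R^m$ and let $\Psi$ be admissible. Then,
for $\nu$-almost every $\theta$:
\begin{enumerate}
\item if $\sum_q\psi(q)<\infty$, then $\sup_T\cN_T(\theta,\Psi)<\infty$;
\item if $\sum_q\psi(q)=\infty$, then $\cN_T(\theta,\Psi)\sim2^m\sum_{q\leq T}\psi(q)$ as
$T\to\infty$.
\end{enumerate}
\end{thm}

This contains the counting theorem of \cite{AG} and removes its proportionality hypothesis. We
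also obtain the divergence half of Gallagher's theorem~\cite{Gal}.

\begin{thm}\label{thm:gal}
Let $\nu$ be a non-degenerate self-affine measure on $\R^m$, and let $\psi:(0,\infty)\to(0,1)$
be non-increasing with $\sum_q\psi(q)(\log q)^{m-1}=\infty$. Then for $\nu$-almost every
$\theta$ there are infinitely many $q\in\N$ with $\prod_i\dist(q\theta_i,\Z)\leq\psi(q)$.
\end{thm}

To state the dynamical result, put $n=m+1$, $G=\SL_n(\R)$ and $\Gamma=\SL_n(\Z)$. Let
$\X=G/\Gamma$ be the space of unimodular lattices and $\mu_\X$ its Haar probability measure.
For $\bt\in[0,\infty)^m$ and $\theta\in\R^m$ write $|\bt|=\sum t_i$, $\tm=\min t_i$ and
\[
 g_\bt=\diag(e^{t_1},\ldots,e^{t_m},e^{-|\bt|}),\qquad
 u(\theta)=\begin{pmatrix}1_m&\theta\\&1\end{pmatrix}.
\]
For a word $\bi=e_1\cdots e_N$ let $\phi_\bi=\phi_{e_1}\circ\cdots\circ\phi_{e_N}$ and
$\lambda_\bi=\lambda_{e_1}\cdots\lambda_{e_N}$. The height $\hgt$ and the Lipschitz norm are
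defined in \S\ref{sub:norms}.

\begin{thm}\label{thm:equi}
Let $\nu$ be a non-degenerate self-affine measure. Let $\mathcal T$ be the cone over a compact
set of non-resonant weights or, if $\nu$ is self-similar, the whole cone $(0,\infty)^m$. Then
there is $\delta_0>0$ such that
\[
 \lambda_\bi\left|\int f\bigl(g_\bt u(\phi_\bi(\theta))x\bigr)\,d\nu(\theta)-\mu_\X(f)\right|
 \ll\hgt(x)\,e^{-\delta_0\tm}\,\|f\|_\Lip
\]
for all $\bt\in\mathcal T$, $x\in\X$, bounded Lipschitz $f:\X\to\R$ and words $\bi$.
\end{thm}

The empty word gives equidistribution of the translates of $\nu$ itself.

\begin{rem}
The proof does not give an explicit $\delta_0$. Resonant weights, unbalanced $\Psi$ and the
convergence half of Gallagher's theorem are not treated here.
\end{rem}

\section{Notation and preliminaries}\label{sec:prelim}

From now on $\nu$ is a non-degenerate self-affine measure. Constants may depend on the system
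defining it and on $\mathcal T$. We write $\fg=\mathrm{Lie}(G)$ and $d=\dim G$.

\subsection{Self-affine measures and their cylinders}
Let $\PP$ be the Bernoulli measure on $\Sigma=\mathcal E^\N$. Then $\nu$ is the law of
$\theta(\omega)=\lim\phi_{\omega|N}(0)$, where $\omega|N$ consists of the first $N$ letters of
$\omega$. The letters in places $N+1,\ldots,N'$ form the word $\omega(N,N']$. We write
$\phi_\bi(\theta)=A_\bi\theta+b_\bi$, and $\PP_\bi$ for $\PP$ conditioned on the cylinder
$[\bi]$.

\begin{lem}\label{lem:good}
For each $D$ there are $c,\kappa>0$ such that, for all polynomials $F$ on $\R^m$ of degree at
most $D$, all words $\bi$ and all $\eps>0$, the quantity $\|F\|_\bi=\max_{\phi_\bi K}|F|$
satisfies
\[
 \|F\|_\bi\geq c^{|\bi|}\max_K|F|,\qquad
 \PP_\bi\bigl(|F(\theta(\omega))|<\eps\|F\|_\bi\bigr)\ll\eps^\kappa .
\]
\end{lem}

\begin{proof}
The restrictions of these polynomials to $K$ form a finite-dimensional space. On it
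$F\mapsto F\circ\phi_e$ is well defined and onto, hence invertible. So
$\|F\|_{\bi e}\geq c\|F\|_\bi$, which gives the first bound. The unit ball of this space is
equicontinuous. Thus there is $l$ such that each $[\bi]$ has a subcylinder, $l$ letters longer,
on which $|F|\geq\|F\|_\bi/2$. Applying this to $j$ consecutive blocks of $l$ letters gives
$\PP_\bi(|F|<c^{jl}\|F\|_\bi/2)\leq(1-\min_e\lambda_e^l)^j$.
\end{proof}

By non-degeneracy, the $\eps$-neighbourhood of any affine hyperplane therefore has
$\nu$-measure $\ll\eps^\kappa$. Let $M:\R^m\to\R^k$ have $k$ singular values at least
$\varsigma$, let $\theta_0\in\R^m$, and let $\theta_1,\ldots,\theta_k$ be independent with law
$\nu$. Writing the determinant as a product of distances to successive spans, we obtain, for
some $\kappa_1>0$,
\begin{equation}\label{eq:det}
 \mathrm{Prob}\Bigl(\bigl|\det\bigl(M(\theta_j-\theta_0)\bigr)_{j=1}^k\bigr|<\eps\varsigma^k\Bigr)
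 \ll\eps^{\kappa_1}.
\end{equation}

\subsection{Products of random matrices}

\begin{lem}\label{lem:LD}
Let $B_e$, $e\in\mathcal E$, be invertible matrices. For each row vector $v\neq0$ there is
$\chi(v)\in\R$ such that, for every $\eps>0$, the probability that
$\bigl|\log\|vB_{\omega|N}\|+\chi(v)N\bigr|>\eps N$ decays exponentially in $N$. The sets
$\{v:\chi(v)\geq\chi\}\cup\{0\}$ are invariant subspaces.
\end{lem}

\begin{proof}
Furstenberg and Kifer~\cite{FK} construct an invariant filtration
$V_0\supset V_1\supset\cdots$ such that the norm on $V_i$ and every non-zero vector of
$V_i/V_{i+1}$ have one almost sure growth rate, which decreases strictly with $i$. Cut $\omega$
into long blocks. The upper deviations follow from submultiplicativity on $V_i$ and Hoeffding's
inequality. All stationary measures on the projective space of $V_i/V_{i+1}$ have the same mean
expansion. So the mean expansion per letter over a block converges uniformly as the block
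grows, and Azuma's inequality bounds the lower deviations.
\end{proof}

Taking exterior powers gives the same estimate for each singular value of $B_{\omega|N}$.

\subsection{Height, norms and Siegel transforms}\label{sub:norms}
We equip $G$ with a right-invariant Riemannian metric and $\X$ with the quotient metric. The
norm $\|f\|_\Lip$ is the sum of the supremum norm and the Lipschitz constant, and $\cS_{2,l}$
is the $L^2$-Sobolev norm of order $l$. Let $\hgt(x)\geq1$ be the largest reciprocal covolume
of a non-zero subgroup of the lattice $x$. By reduction theory, $x$ has a representative in $G$
of norm $\ll\hgt(x)^{O(1)}$, and its injectivity radius is $\gg\hgt(x)^{-O(1)}$.

Exponential mixing (see~\cite[\S2.4]{KM96}) provides $l$ and $\kappa>0$ with
\begin{equation}\label{eq:mix}
 \Bigl|\int f_1(gx)f_2(x)\,d\mu_\X(x)-\mu_\X(f_1)\mu_\X(f_2)\Bigr|
 \ll\|g\|^{-\kappa}\cS_{2,l}(f_1)\cS_{2,l}(f_2).
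\end{equation}
By smoothing, this also holds with Lipschitz norms and a smaller $\kappa$.

For $\varphi\in C_c(\R^n)$ put $\widehat\varphi(x)=\sum_{v\in x\setminus\{0\}}\varphi(v)$. As
$n\geq3$, the formulae of Siegel and Rogers~\cite{Rog} show that $\widehat\varphi$ has mean
$\int\varphi$ and variance $\ll\int\varphi^2$. A lattice $x$ has $\ll(1+r)^n\hgt(x)$ points of
norm at most $r$, and $\hgt\in L^p(\X)$ for $p<n$; see~\cite[\S3]{EMM}.

\subsection{Flattening}
The next result rests on de Saxc\'e's product theorem~\cite{dS}. Here $P_\delta$ is the
normalised indicator function of the $\delta$-ball about the identity, $H^{(\rho)}$ is the
$\rho$-neighbourhood of $H$, and distances are taken in the matrix norm on $\Ad(G)$.

\begin{thm}[{\cite[Lem.~4.1]{BISG}}]\label{thm:flat}
Given $\alpha,\kappa>0$ there is $\gamma>0$ such that the following holds for small $\delta$.
Let $\mu$ be a symmetric probability measure on $\Ad(G)$, supported in the ball of radius
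$\delta^{-\gamma}$. Suppose that $\|\mu*P_\delta\|_2\geq\delta^{-\alpha}$, and that
$\mu*\mu(H^{(\rho)})\leq\delta^{-\gamma}\rho^\kappa$ for all $\rho\geq\delta$ and all proper
closed connected subgroups $H$. Then
$\|\mu*\mu*P_\delta\|_2\leq\delta^\gamma\|\mu*P_\delta\|_2$.
\end{thm}

Let $\cF$ be a flag variety on which $G$ acts from the right, with volume $|\cdot|$.

\begin{cor}\label{cor:flat}
Given $\beta,\kappa>0$ there is $\eps>0$ such that the following holds for small $\delta$. Let
$\mu$ be a symmetric probability measure on $\{g\in G:\|g\|\leq\delta^{-\eps}\}$ such that
\begin{equation}\label{eq:NC}
 \mu\{g:\dist(\Ad(g)\fw,\fw')\leq\rho\}\leq\delta^{-\eps}\rho^\kappa\qquad(\rho\geq\delta)
\end{equation}
for all proper non-zero subspaces $\fw,\fw'\subset\fg$ of equal dimension. If $S\subset\cF$ is
a union of $\delta$-balls with $|S|\leq\delta^\beta$, then
$\int|Sg\cap S|\,d\mu(g)\leq\delta^\eps|S|$.
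\end{cor}

\begin{proof}
Condition \eqref{eq:NC} passes to convolution powers, and every proper closed connected
subgroup stabilises some $\fw$. Iterating Theorem~\ref{thm:flat}, we find an even
$N=N(\beta,\kappa)$ with $\|\mu^{*N}*P_\delta\|_2\leq\delta^{-\beta/4}$, provided that $\eps$
is small.

Let $S'$ be the $O(\delta)$-neighbourhood of $S$, and let $J(g)=|S\cap S'g^{-1}|$ for
$\|g\|\leq2\delta^{-N\eps}$. Then $J\leq|S|$ and $\int J\,dg\leq\delta^{-O(N\eps)}|S|^2$. The
Jacobians of these $g$ on $\cF$ are $\delta^{\pm O(N\eps)}$. So for the unitary representation
$\pi$ on $L^2(\cF)$, Cauchy--Schwarz gives
\[
 \langle\pi(\mu)^N1_S,1_S\rangle\leq\delta^{-O(N\eps)}\int J\cdot(\mu^{*N}*P_\delta)\,dg
 \leq\delta^{-\beta/4-O(N\eps)}|S|^{3/2}\leq\delta^{\beta/4-O(N\eps)}|S| .
\]
As $\pi(\mu)$ is self-adjoint, Jensen's inequality yields
$\langle\pi(\mu)1_S,1_S\rangle\leq\delta^{\beta/(4N)-O(\eps)}|S|$. The claim follows for small
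$\eps$.
\end{proof}

\section{Non-divergence estimates}\label{sec:nondiv}

Let $\mathcal P_D$ be the space of functions on $G$ given by polynomials of degree at most $D$
in the matrix entries, equipped with some norm. In this section we prove the following.

\begin{prop}\label{prop:nondiv}
For each $D$ there are $\eps_0,\kappa_0,C_0>0$ with the following property. Let $\tm$ be large,
$|\bi|\leq\eps_0\tm$, and let $h,h'\in G$ have norm at most $e^{\eps_0\tm}$. Put
$Y=hg_\bt u(\theta(\omega))h'$. Then for $R\geq1$, $\rho\in[e^{-\eps_0\tm},1]$ and
$F\in\mathcal P_D$ of norm one,
\begin{align}
 \PP_\bi\bigl(\hgt(Y\Gamma)>R\bigr)&\ll R^{-\kappa_0},\label{eq:cusp}\\
 \PP_\bi\bigl(\exists\gamma\in\Gamma:\ \|Y\gamma\|\leq R,\ |F(Y\gamma)|\leq\rho\bigr)
 &\ll R^{C_0}\rho^{\kappa_0}.\label{eq:var}
\end{align}
If $\bi$ is empty and $h=h'=1$, then \eqref{eq:cusp} holds for all $\bt\in[0,\infty)^m$.
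\end{prop}

We need an expansion lemma. For curves, statements of this kind are due to Shah~\cite{Shah}.
Our proof is a Kempf--Ness argument; compare the use of invariant theory in~\cite{Yang}.

\begin{lem}\label{lem:expand}
Let $V$ be a finite-dimensional representation of $G$ without non-zero fixed vectors. There is
$c>0$ such that $\max_{\theta\in K}\|g_\bt u(\theta)v\|\gg e^{c\tm}\|v\|$ for all $v\in V$ and
$\bt\in[0,\infty)^m$.
\end{lem}

\begin{proof}
Fix $\bt\in(0,\infty)^m$ and $a=\log g_\bt$. For a non-zero vector $v$ in any representation,
let $\tau(v)$ be the largest eigenvalue of $a$ that occurs in $v$.

\smallskip\noindent\textbf{Step 1: Subspaces.}
Let $0\neq r\in\bigwedge^j\R^n$ with $0<j<n$. Write $r=r'+r''\wedge e_n$, where $r',r''$ belong
to the exterior algebra of $\R^m$. The component of $u(\theta)r$ in $\bigwedge^j\R^m$ is
$r'+r''\wedge\theta$, a non-zero affine function of $\theta$. Hence $\tau(u(\theta)r)>0$ for
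$\nu$-almost every $\theta$.

\smallskip\noindent\textbf{Step 2: Balancing.}
Let $\alpha_1\leq\cdots\leq\alpha_n$ be the eigenvalues of $a$. Let $V_i$ be the coordinate
subspace belonging to the first $i$ of them, and $v_i$ its wedge vector. Put
\[
 \Theta(h)=\sum_{i<n}(\alpha_{i+1}-\alpha_i)\int\log\|hu(-\theta)v_i\|\,d\nu(\theta).
\]
Let $Z\neq0$ be symmetric and traceless, with eigenvalues $z_1\leq\cdots\leq z_n$, corresponding
flag $(R_j)$ and wedge vectors $r_j$. The function $s\mapsto\Theta(e^{sZ})$ is convex, and its
slope at $+\infty$ is
\begin{multline*}
 \int\sum_{i,j}(\alpha_{i+1}-\alpha_i)(z_{j+1}-z_j)
 \Bigl(\frac{ij}n-\dim\bigl(V_i\cap u(\theta)R_j\bigr)\Bigr)d\nu(\theta)\\
 =\sum_j(z_{j+1}-z_j)\int\tau(u(\theta)r_j)\,d\nu(\theta).
\end{multline*}
This is positive by Step~1, so $\Theta$ attains its minimum at some $h\in G$. Write
$hu(-\theta)=k_\theta q_\theta$ with $k_\theta\in\SO(n)$ and $q_\theta$ preserving $(V_i)$, and
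put $a_\theta=k_\theta ak_\theta^{-1}$. The derivative of $\Theta(e^{sZ}h)$ at $s=0$ is
$-\int\mathrm{tr}(Za_\theta)\,d\nu$, whence $\int a_\theta\,d\nu=0$. Since $q_\theta$ preserves
$\tau$, the largest eigenvalue of $a_\theta$ occurring in $hv$ is $\tau(u(\theta)v)$.

\smallskip\noindent\textbf{Step 3: If $0\neq v\in V$, then $\tau(u(\theta)v)>0$ for some
$\theta\in K$.}
Suppose not. Choose an inner product on $V$ for which symmetric matrices act self-adjointly.
Then $\langle a_\theta hv,hv\rangle\leq0$ has mean zero, so $a_\theta hv=0$ for almost every
$\theta$. Let $\fh$ be the Lie algebra generated by these $a_\theta$. It is closed under
transposition. It is also irreducible on $\R^n$: the trace of $a_\theta$ on a proper invariant
subspace would be almost surely positive by Step~1, and yet have mean zero.

After an orthogonal conjugation, $a\in\fh$. Let $\fu$ be the Lie algebra of $u(\R^m)$. The
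eigenvalues of $\mathrm{ad}(a)$ exceed $|\bt|$ on $\fu$, are below $-|\bt|$ on $\fu^{\mathsf T}$,
and lie in between on the block diagonal matrices. So $\fh$ is the sum of its intersections
with these three spaces, and $\R e_n+(\fh\cap\fu)e_n$ is $\fh$-invariant. It follows that
$\fh\supset\fu+\fu^{\mathsf T}$, and so $\fh=\fg$. Thus $v$ is $G$-fixed, a contradiction.

\smallskip\noindent\textbf{Step 4: Uniformity.}
Fix a unit vector $v$. The function $\bt\mapsto\max_{\theta\in K}\tau(u(\theta)v)$ is a maximum
of finitely many linear forms and is positive on the open cone. Cut the closed cone into
polyhedral cones on which both it and $\tm$ are linear. Comparing them on the edges shows that
it is at least $c\tm$ for some $c>0$. The components that are non-zero for $v$ stay bounded
below near $v$, so compactness of the unit sphere finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nondiv}]
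We use the non-divergence theorem of \cite{KM98}, in the version for Besicovitch spaces and
Federer measures of \cite{KT}. It applies to the ultrametric space $[\bi]$ with the measure
$\PP_\bi$, and the functions involved are good by Lemma~\ref{lem:good}. It states the
following. Let $B:\R^m\to\mathrm{GL}_N(\R)$ be polynomial of bounded degree, and suppose that
for every non-zero primitive $\Delta\leq\Z^N$ the covolume of $B(\theta)\Delta$ has maximum
$\gg1$ on $\phi_\bi K$. Then
\begin{equation}\label{eq:KT}
 \PP_\bi\bigl(B(\theta(\omega))\Z^N\text{ has a non-zero vector shorter than }\eps\bigr)\ll\eps^\kappa .
\end{equation}

In a fixed rational representation of $G$, the invariant complement of the fixed vectors is
rational. So Lemmas~\ref{lem:good} and~\ref{lem:expand} give, for small $\eps_0$,
\begin{equation}\label{eq:big}
 \max_{\omega\in[\bi]}\|Yv\|\geq e^{\eps_0\tm}
 \quad\text{for each integral vector $v$ not fixed by $G$.}
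\end{equation}
Applied to the exterior powers of $\R^n$, this and \eqref{eq:KT} prove \eqref{eq:cusp}. The
last assertion of the proposition follows in the same way from Lemma~\ref{lem:expand}.

For \eqref{eq:var}, let $V=\mathcal P_D^*$ and $N=\dim V$. Let $\mathrm{ev}_g\in V$ be
evaluation at $g$, and let $G$ act by $g\,\mathrm{ev}_{g'}=\mathrm{ev}_{gg'}$. The vectors
$\mathrm{ev}_\gamma$, $\gamma\in\Gamma$, generate a lattice $V_\Z$ of $V$. We measure covolumes
in the Euclidean norm
\[
 \|v\|_*^2=\rho^{2/N}\bigl(\|v\|^2+\rho^{-2}v(F)^2\bigr),
\]
for which $V_\Z$ has covolume $\asymp1$. Among the $G$-invariant rational subspaces other than
$V$, choose $V'$ of least covolume, where $\{0\}$ has covolume $1$. The covolume of
$Y(V'\cap V_\Z)$ does not depend on $\omega$ and is at most $1$.

The quotient lattice $Y(V_\Z/(V'\cap V_\Z))$ satisfies the hypothesis of \eqref{eq:KT}. For
invariant subspaces this follows from the choice of $V'$, and for the others from
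\eqref{eq:big}. No $\mathrm{ev}_\gamma$ lies in $V'$, because its $G$-orbit spans $V$. On the
event in \eqref{eq:var} we have $\|Y\mathrm{ev}_\gamma\|_*\ll R^D\rho^{1/N}$. So the quotient
lattice has a non-zero vector of at most this length, and \eqref{eq:KT} applies.
\end{proof}

\section{Reduction to a window of times}\label{sec:window}

Until the end of Section~\ref{sec:prop} we assume that Theorem~\ref{thm:equi} fails. We apply
Proposition~\ref{prop:nondiv} with the degree $D=D(m)$ of Lemma~\ref{lem:alg} below, and we
assume $\eps_0<1/(2\max\chi_i)$.

Given $1\leq k\leq m$ and $L>0$, put $E=\mathrm{span}(e_1,\ldots,e_k)$ and
\[
 a_s=\diag\bigl(e^{sL/(k+1)}1_k,\ 1_{m-k},\ e^{-skL/(k+1)}\bigr).
\]
Suppose we are also given $\bt$, $x$, a rotation $O\in\SO(m)\subset G$, a stopping time $N(-1)$
on $\Sigma$ and $\chi>0$. For $s\in[-1,0]$ put $N(s)=N(-1)+\lfloor(1+s)L/\chi\rfloor$. We call
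$\omega|N(s)$ the \emph{past} at time $s$, and the remaining sequence $\omega^s\in\Sigma$ the
\emph{future}. Then
\[
 y_s:=a_sOg_\bt u(\theta(\omega))x=\tilde y_s\Gamma,\qquad
 \tilde y_s=u\bigl(M_s\theta(\omega^s)\bigr)z_s .
\]
Here the matrix $M_s$ is defined by requiring that $u(M_s\xi)$ be the conjugate of
$u(A_{\omega|N(s)}\xi)$ by $a_sOg_\bt$, and $z_s\in G$ is a representative of least norm of
$a_sOg_\bt u(b_{\omega|N(s)})x$. Both depend only on the past. Let $\bar M_s:\R^m\to E$ consist
of the first $k$ rows of $M_s$.

\begin{prop}\label{prop:window}
There are $k$, $\chi$ and a sequence of such data with $L\to\infty$, $L\leq\eps_0\tm$ and
$\hgt(x)=e^{o(L)}$, accompanied by functions $f$ with $\mu_\X(f)=0$ and $\|f\|_\Lip\ll1$, words
$\bi$ with $|\bi|\leq\min(\eps_0\tm,N(-1))$, and events $\Omega\subset[\bi]$ with
$\PP_\bi(\Omega)=e^{-o(L)}$, such that the following hold uniformly on $\Omega$ and for
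$-1\leq s\leq s'\leq0$.
\begin{enumerate}[label=\textup{(W\arabic*)}]
\item $\int f(a_{-s}u(M_s\theta)z_s\Gamma)\,d\nu(\theta)\geq e^{-o(L)}$.
\item $\|z_s\|$ and the $k$ singular values of $\bar M_s$ are $e^{o(L)}$, and
$\|M_s-\bar M_s\|\leq e^{-L}$.
\item If $\omega,\omega'\in\Omega$ have the same letters between times $s$ and $s'$, then
\[\|\bar M_{s'}(\omega)-\bar M_{s'}(\omega')\|\leq e^{o(L)}\|\bar M_s(\omega)-\bar M_s(\omega')\|.\]
\item If $k=m$, then $|\det M_s|$ takes $e^{o(L)}$ values.
\end{enumerate}
\end{prop}

\begin{proof}
We pass to subsequences freely.

\smallskip\noindent\textbf{Step 1: The event.}
For each $j$ the theorem fails with $\delta_0=1/j$ and implied constant $j$. This gives a
sequence $(\bt,x,f,\bi_0)$ with $\mu_\X(f)=0$, $\|f\|_\Lip\leq2$ and
\[
 \int_{[\bi_0]}f(g_\bt u(\theta(\omega))x)\,d\PP\geq j\hgt(x)\eta,\qquad\eta=e^{-\tm/j}.
\]
Hence $\tm\to\infty$, and both $\log\hgt(x)$ and $|\bi_0|$ are $o(\tm)$. Let
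$\Omega\subset[\bi_0]$ be the event that the conditional expectation of the integrand given
$\omega|N$ exceeds $\eta/2$ for all $N\geq|\bi_0|$. Optional stopping gives
$\PP_{\bi_0}(\Omega)\geq\eta/4$. So $\PP(\Omega)=e^{-o(\tm)}$, and we may remove from $\Omega$
events of exponentially small probability. We shall take $L=\eps\tm$ for a small constant
$\eps$. Then (W1) holds once $f$ is replaced by $f\circ O^{-1}$.

Let $\Lambda=\diag(e^{t_i+|\bt|})$, so that $g_\bt u(\xi)g_\bt^{-1}=u(\Lambda\xi)$.

\smallskip\noindent\textbf{Step 2: Self-similar measures.}
Assume that $(\max_jt_j-t_i)/\tm$ converges in $[0,\infty]$ for each $i$. Let $O$ carry the
span of the coordinates with limit $0$ to $E$. Take $\bi=\bi_0$ and $\chi=\chi_1$, and let
$N(-1)$ be the first $N$ with $\|\Lambda\|\|A_{\omega|N}\|\leq e^L$. By Lemma~\ref{lem:LD},
applied to the next $O(L)$ letters, we may assume that
$\|\Lambda\|\|A_{\omega|N(s)}\|=e^{-sL+o(L)}$ on $\Omega$. For small $\eps$ this gives (W3) and
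the assertions on $M_s$ in (W2). If $k=m$, then $|\bt|\ll L$. The pasts then have length
$O(L)$, so $\det M_s$ takes $L^{O(1)}$ values.

\smallskip\noindent\textbf{Step 3: Non-resonant cones.}
Now $t=|\bt|\asymp\tm$, and we may assume that $\bt/t$ tends to a non-resonant $\bw$. Let $I$
be the set of indices maximising $(1+w_i)/\chi_i$. These share one exponent $\chi$. Put
$N_*=\lfloor t(1+w_i)/\chi\rfloor$ for $i\in I$. Let $V$ be the smallest invariant space of row
vectors containing $\R^I$, and let $B_e$ be the restriction of $e^\chi A_e$ to $V$.

By Lemma~\ref{lem:LD} there are $p\geq1$ and $\gamma>0$ such that we may assume the following
on $\Omega$, for all $N\leq N'\leq N_*$. The $i$-th row of $A_{\omega|N}$ has norm
$e^{-\chi_iN+o(t)}$. The first $p$ singular values of $B_{\omega(N,N']}$ are $e^{o(t)}$, and
the others are at most $e^{-\gamma(N'-N)+o(t)}$.

Let $N_1=\lfloor\eps_0\tm\rfloor$. For $N_1\leq N\leq N_*$ and $v\in V$ we claim that
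\begin{equation}\label{eq:equiv}
 e^{-o(t)}\|vB_{\omega|N}\|\leq\|vB_{\omega|N_1}\|
 \leq e^{o(t)}\bigl(\|vB_{\omega|N}\|+e^{-\gamma N_1}\|v\|\bigr).
\end{equation}
The first inequality is clear. Let $V^+$ be spanned by the first $p$ singular directions of
$B_{\omega|N_1}$. By the first inequality, $B_{\omega|N}$ has norm at most
$e^{-\gamma N_1+o(t)}$ on $(V^+)^\perp$. Since its $p$-th singular value is $e^{o(t)}$, it is
bounded below by $e^{-o(t)}$ on $V^+$. The second inequality follows.

Consider the maps $C_N:v\mapsto e^{-\chi N_*}v\Lambda B_{\omega|N}$ on $\R^I$, and note that the
diagonal entries of $e^{-\chi N_*}\Lambda$ on $\R^I$ are $e^{o(t)}$. The largest singular value
of $C_{N_*}$ is $e^{o(t)}$. Write the singular values as $e^{-\varsigma_it}$. Under
$\PP(\cdot\mid\Omega)$, the laws of $(\min(\varsigma_i,1))_i$ converge along a subsequence. We
restrict $\Omega$ so that this vector lies in slowly shrinking neighbourhoods of a point in the
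support of the limit. Then, for some $k\geq1$ and $c>0$, exactly $k$ singular values are
$e^{o(t)}$ and the others are at most $e^{-ct}$.

Choose $\bi$ of length $N_1$ with $\PP_\bi(\Omega)\geq\PP(\Omega)$, and intersect $\Omega$ with
$[\bi]$. Now $C_{N_1}$ does not depend on $\omega$. Let $E'\subset\R^I$ be spanned by its first
$k$ singular directions. By \eqref{eq:equiv}, for some $c'>0$ and all $N_1\leq N\leq N_*$, the
map $C_N$ has singular values $e^{o(t)}$ on $E'$, and norm at most $e^{-c't}$ on the orthogonal
complement of $E'$ in $\R^I$. Decreasing $c'$, we may assume that the rows of
$\Lambda A_{\omega|N}$ with index outside $I$ have norm at most $e^{-c't}$ for
$N_*-c't\leq N\leq N_*$. Let $O$ carry $E'$ to $E$, and put
$N(-1)=N_*-\lfloor L/\chi\rfloor$. For small $\eps$ we obtain the assertions on $M_s$ in (W2).
Property (W3) holds because the rows of $\bar M_s$ lie in $V$, and (W4) holds as in Step~2.

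\smallskip\noindent\textbf{Step 4: Heights.}
Apply \eqref{eq:cusp} at the $O(L)$ times $s\in L^{-1}\Z\cap[-1,0]$, with
$R^{\kappa_0}=L^2/\PP_\bi(\Omega)$. After removing a proportion $o(1)$ of $\Omega$ we have
$\hgt(y_s)=e^{o(L)}$ for all $s$, and hence $\|z_s\|=e^{o(L)}$.
\end{proof}

\section{Growth of entropy}\label{sec:growth}

We work with $\PP_\Omega=\PP(\cdot\mid\Omega)$, and take limits along a fixed non-principal
ultrafilter on the sequence. For a random variable $Z$ with $e^{O(L)}$ values, put
\[
 h(Z\mid Z')=\lim H(Z\mid Z')/L,
\]
where $H$ is Shannon entropy. The normalised mutual information $\iota(Z;Z'\mid Z'')$ is
defined in the same way. We say that $Z'$ \emph{determines} $Z$ if, given $Z'$, there are
$e^{o(L)}$ possible values of $Z$; then $h(Z\mid Z')=0$. Under $\PP_\bi$ the future has law
$\PP$ and is independent of the past. Hence, under $\PP_\Omega$,
\begin{equation}\label{eq:indep}
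 I(\text{past};\text{future})\leq-\log\PP_\bi(\Omega)=o(L).
\end{equation}

For a point $y$ of a manifold, $[y]_r$ denotes its Voronoi cell with respect to a maximal
$e^{-rL}$-separated set. All our points of $\X$ have injectivity radius $e^{-o(L)}$. We use
only scales $r$ and time steps smaller than $1/10$ when comparing points, so the difference
between $M_s$ and $\bar M_s$ is negligible. Put
\[
 \Phi_\sigma(s,r)=h\bigl([y_s]_r\bigm|[M_s]_\sigma,\ \omega^s\bigr).
\]
The aim of this section is to show that this entropy is almost maximal at some time.

\begin{prop}\label{prop:growth}
There is $c_0=c_0(m)\in(0,1/4)$ such that for each $\beta>0$ there are $\sigma\in(0,1/100)$ and
$s\in[-1,-1/4]$ with $\Phi_\sigma(s,r)\geq dr-\beta\sigma$ for all $r\in(0,c_0\sigma]$.
\end{prop}

Relative to the blocks of $a_s$, let $U^+$ be the upper unipotent group and $P^-$ the lower
triangular group. Put $\cF=P^-\backslash G$ and $d_0=\dim\cF=\dim U^+$. Note that
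$u(\R^m)\subset U^+$ and that $u(E)$ is central in $U^+$. For $\xi\in\R^m$ define the
transvection
\[
 T_s(\omega,\xi)=z_s^{-1}u(\bar M_s\xi)z_s=\tilde y_s^{-1}u(\bar M_s\xi)\tilde y_s .
\]
If the future $\omega^s$ is replaced by $\alpha'\in\Sigma$, then the flag $P^-\tilde y_s$ is
multiplied on the right by $T_s(\omega,\theta(\alpha')-\theta(\omega^s))$, up to a negligible
error.

\subsection{The transvections avoid subgroups}
We do not know how $M_s$ is correlated with $y_s$. The next lemma allows any correlation.

\begin{lem}\label{lem:alg}
There is $D=D(m)$ such that for each $A\in\N$ there is $C\geq A$ for which the following holds
for all large $R$. Let $\Delta>0$, and let $\fw_0,\ldots,\fw_k$ be proper non-zero subspaces of
$\fg$ of equal dimension. Let $Y(R,\rho)$ be the set of $y\in G$ with $\|y\|\leq R$ for which
there are $\eta_1,\ldots,\eta_k\in E$ satisfying
\[
 \|\eta_j\|\leq R,\qquad|\det(\eta_j)|\geq R^{-1},\qquad
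 \dist\bigl(\Ad(y^{-1}u(-\eta_j)y)\fw_0,\fw_j\bigr)\leq\rho,
\]
and also $|\det(\eta_j)|=\Delta$ if $k=m$. Then some $F\in\mathcal P_D$ of norm one satisfies
$|F|\leq R^{-A}$ on $Y(R,R^{-C})$.
\end{lem}

\begin{proof}
\textbf{Step 1: $Y(R,0)$ has empty interior.}
Otherwise semialgebraic choice gives $C^1$ witnesses $\eta_j(y)$ on an open set. Each
$T_j(y)=y^{-1}u(\eta_j(y))y$ then stays in one coset $Hg_j$ of the stabiliser $H$ of $\fw_0$.
Let $\fh\neq\fg$ be the Lie algebra of $H$, and $\fm$ its orthogonal complement for the trace
form. Differentiating $T_j$ along $e^{sZ}y$ gives
\[
 \Ad(u(\eta_j))Z-Z\in\Ad(y)\fh+\mathrm{Lie}(u(E))\qquad(Z\in\fg).
\]
Put $\ell=e_n^{\mathsf T}y$ and $E'=y^{-1}E\subset\ker\ell$. These range over an open set of
pairs. By duality, and since the $\eta_j$ span $E$, every $Z\in\fm$ with $\ell Z|_{E'}=0$
commutes with all the matrices $c\ell$, $c\in E'$. This means that $\ell Z=\lambda\ell$ and
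$Z|_{E'}=\lambda$ for some scalar $\lambda$.

Thus $\fm_\ell=\{Z\in\fm:\ell Z\in\R\ell\}$ has codimension at most $k$ in $\fm$. Varying $E'$
with $\ell$ fixed, we see that each $Z\in\fm_\ell$ acts by a single scalar on $\ker\ell$ and on
the quotient. This scalar is zero because $Z$ is traceless. Therefore
\begin{equation}\label{eq:ml}
 \fm_\ell\subset\{c\ell:c\in\ker\ell\}.
\end{equation}

Suppose that $\dim\fm>k$. For independent $\ell_1,\ldots,\ell_n$ the spaces $\fm_{\ell_i}$ are
independent, so $n(\dim\fm-k)\leq\dim\fm$. This forces $k=m$ and
$\fm=\bigoplus_i\R c_i\ell_i$. For a further generic $\ell$, a non-zero element $c\ell\in\fm$
must then have $c\in\bigcap_i\R c_i\subset\bigcap_i\ker\ell_i=\{0\}$, which is absurd. So
$\dim\fm\leq k$.

It is classical that a proper subalgebra of $\fg$ has codimension at least $m$, with equality
only for the stabiliser of a line or of a hyperplane. Hence $k=m$ and $\fh$ is such a
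stabiliser. For a hyperplane $\ker\ell_0$, any non-zero $c\in\ker\ell\cap\ker\ell_0$ gives
$c\ell_0\in\fm_\ell$, contrary to \eqref{eq:ml} for generic $\ell$. So $H$ fixes a line $\R v$,
and
\[
 T_j(y)^{-1}v=v-(\ell v)\,y^{-1}\eta_j(y)
\]
stays on a fixed line. Where $\ell v\neq0$, it follows that $(\ell v)y^{-1}\eta_j(y)$ depends
only on $\R\ell$. Replacing $y$ by $\diag(\lambda,\ldots,\lambda,\lambda^{-m})y$ therefore
multiplies every $\eta_j$ by $\lambda^n$. This contradicts $|\det(\eta_j)|=\Delta$.

\smallskip\noindent\textbf{Step 2: Quantification.}
The sets $Y(R,\rho)$ form a semialgebraic family in all the parameters. By elimination of
quantifiers, the boundary of each lies in the zero set of some $F\in\mathcal P_D$ of norm one,
with $D=D(m)$. Let $\rho_0(R)$ be the supremum of those $\rho\leq1$ such that, for all choices
of $\fw_j$ and $\Delta$, the set $Y(R,\rho)$ contains no ball
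$\{qy:q\in G,\ \|q-1\|<R^{-A-D-1}\}$. By Step~1 and compactness, $\rho_0(R)>0$. As $\rho_0$ is
semialgebraic, there is $C\geq A$ with $\rho_0(R)>R^{-C}$ for large $R$. The ball about any
$y\in Y(R,R^{-C})$ then meets the boundary of this set, and so $|F(y)|\ll R^{-A-1}$.
\end{proof}

\begin{lem}\label{lem:NC}
Fix $s$ and $\theta_0\in K$. Let $\mu_{\theta_0}$ be the law of
$T_s(\omega,\theta-\theta_0)T_s(\omega',\theta-\theta_0)^{-1}$, where
$\omega,\omega'\sim\PP_\Omega$ and $\theta\sim\nu$ are independent. This measure is symmetric
and is supported on elements of norm $e^{o(L)}$. There is $\kappa=\kappa(\nu)>0$ such that,
uniformly in $\theta_0$ and in $\fw,\fw'$ as in \eqref{eq:NC},
\[
 \mu_{\theta_0}\{g:\dist(\Ad(g)\fw,\fw')\leq\rho\}\leq e^{o(L)}\rho^\kappa\qquad(\rho\geq e^{-L}).
\]
\end{lem}

\begin{proof}
Only the inequality needs proof. Call its left side $p$. Take independent
$\theta_1,\ldots,\theta_k$ and a single pair $\omega,\omega'$. By Jensen's inequality, with
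probability at least $p^k$ the event occurs for all $\theta_j$. In that case, for
$1\leq j\leq k$,
\[
 \dist\bigl(\Ad(T_s(\omega,\theta_j-\theta_0)^{-1})\fw',\fw_j\bigr)\leq e^{o(L)}\rho=:R^{-C},
 \qquad\fw_j=\Ad(T_s(\omega',\theta_j-\theta_0)^{-1})\fw .
\]
Here $C$ is given by Lemma~\ref{lem:alg} for some $A\geq(C_0+1)/\kappa_0$. We may assume that
$R$ is large and exceeds the norms of $\tilde y_s$ and of $\eta_j=\bar M_s(\theta_j-\theta_0)$,
since otherwise $\rho\geq e^{-o(L)}$.

By \eqref{eq:det}, the event $|\det(\eta_j)|<R^{-1}$ has probability at most
$e^{o(L)}R^{-\kappa_1}$. Outside it, $\tilde y_s(\omega)\in Y(R,R^{-C})$ with $\fw_0=\fw'$ and,
if $k=m$, with one of the $e^{o(L)}$ values of $\Delta$ allowed by (W4). Fix $\omega'$ and the
$\theta_j$. By Lemma~\ref{lem:alg} and \eqref{eq:var}, this last event has
$\PP_\Omega$-probability at most $e^{o(L)}R^{C_0-A\kappa_0}$. So
$p^k\leq e^{o(L)}(R^{-\kappa_1}+R^{-1})$.
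\end{proof}

\subsection{The flag forgets the past}

\begin{lem}\label{lem:markov}
For each $\eps>0$ there are $\sigma\in(0,1/100)$, $s\in[-1,-1/2]$ and a function $\Pi$ of the
past at time $s$ with the following properties, where $\delta=e^{-\sigma L}$ and
$\zeta=[P^-\tilde y_s]_\sigma$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\iota(\zeta;\Pi\mid\omega^s)\leq\eps\sigma$.
\item If $\omega,\omega'\in\Omega$ have the same $\Pi$, then
$\|M_s(\omega')-M_s(\omega)\|\leq e^{o(L)}\delta$ and $z_s(\omega')=vqz_s(\omega)$, where
$v\in U^+$, $\|v\|=e^{o(L)}$ and $\|q-1\|\leq e^{o(L)}\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
For $J=[s,s']$ define $\gamma(J)\in\Gamma$ by $a_{s'-s}\tilde y_s=\tilde y_{s'}\gamma(J)$.
Equivalently,
\begin{equation}\label{eq:gamma}
 z_{s'}\gamma(J)=a_{s'-s}\,u\bigl(M_sb_{\omega(N(s),N(s')]}\bigr)z_s ,
\end{equation}
so $\gamma(J)$ depends only on the past at time $s'$. Put $w(J)=h(\gamma(J)\mid\omega^s)$. As
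$\gamma$ is a cocycle, $w$ is subadditive. As $\|\gamma(J)\|\leq e^{|J|L+o(L)}$, we have
$w(J)\leq n^2|J|$.

For dyadic $\tau$, let $W(\tau)$ be the sum of $w(J)$ over the partition of $[-1,-1/2]$ into
intervals of length $\tau$. It is bounded, and it increases as $\tau$ decreases. Put
$\eps'=\eps/(4n)$, and choose $\tau_0<1/100$ with $W(\tau)\leq W(\tau_0)+\eps'$ for all $\tau$.
Let $\tau$ be much smaller than $\tau_0$, and put $\sigma=\tau/(k+1)$.

Suppose that $J=[s,s+\tau]$ lies in the interval $[s_0,s_0+\tau_0]$ of the coarser partition.
Let $\Pi_J$ consist of $[z_{s_0}]_\sigma$, $[M_{s_0}]_\sigma$, the letters between times $s_0$
and $s$, and the $\gamma(J')$ for the intervals $J'\subset[s_0,s]$ of the finer partition. The
first two items have entropy $O(\sigma)$. So the chain rule gives
\[
 \sum_Jh\bigl(\gamma(J)\mid\Pi_J,\omega^s\bigr)\geq W(\tau_0)-O(\sigma/\tau_0)\geq W(\tau)-2\eps'.
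\]
There are $1/(2\tau)$ terms. Hence some $J$ has
$\iota(\gamma(J);\Pi_J\mid\omega^s)\leq4\eps'\tau\leq\eps\sigma$. Put $\Pi=\Pi_J$.

If $\omega,\omega'$ have the same $\gamma(J)$, then
$\tilde y_s(\omega')\tilde y_s(\omega)^{-1}$ and its conjugate by $a_\tau$ both have norm
$e^{o(L)}$. The blocks of the former above the diagonal are then at most $e^{o(L)}\delta$. So
$\gamma(J)$ determines $\zeta$, and (i) follows.

The bound on $M_s$ in (ii) follows from (W3). By \eqref{eq:gamma},
$z_s(\omega')z_s(\omega)^{-1}$ is the conjugate by $a_{s-s_0}$ of an element within
$e^{o(L)}\delta$ of the identity. Factor that element in $U^+P^-$. Conjugation does not enlarge
the second factor, and the bound on $v$ then follows from (W2).
\end{proof}

\begin{lem}\label{lem:full}
For each $\beta\in(0,1/3)$ there is $\eps>0$ such that the data of Lemma~\ref{lem:markov}
satisfy $h(\zeta\mid\omega^s)\geq(d_0-3\beta)\sigma$.
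\end{lem}

\begin{proof}
Suppose not. Let $p(\cdot\mid\alpha)$ be the law of $\zeta$ given $\omega^s=\alpha$. By
Markov's inequality, $p(\zeta\mid\omega^s)\geq\delta^{d_0-2\beta}$ with probability at least
$\beta/d_0$. By (i) and \eqref{eq:indep}, the mutual information of $\Pi$ and
$(\zeta,\omega^s)$ is at most $2\eps\sigma L$. The negative part of an information density has
mean at most $1$. Hence the value of $\Pi$ that occurs satisfies
\begin{equation}\label{eq:dens}
 \PP_\Omega(\Pi\mid\zeta,\omega^s)\leq\delta^{-\sqrt\eps}\,\PP_\Omega(\Pi)
\end{equation}
with probability at least $1-3\sqrt\eps$. For small $\eps$, dyadic pigeonholing gives
$q\geq\delta^{d_0-2\beta}$ and $\Omega'\subset\Omega$ with $\PP_\bi(\Omega')=e^{-o(L)}$, on
which \eqref{eq:dens} holds and $q\leq p(\zeta\mid\omega^s)\leq2q$.

Let $\mathcal Z(\alpha)$ be the set of cells $c$ with $q\leq p(c\mid\alpha)\leq2q$. Let
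$S(\alpha)$ be the $e^{o(L)}\delta$-neighbourhood of their union, with the factor $e^{o(L)}$
large enough for \eqref{eq:incl} below. Putting $V=\delta^{d_0}/q\leq\delta^{2\beta}$, we have
$|S(\alpha)|\leq e^{o(L)}V$.

Choose a past and two futures $\alpha,\alpha'$ independently under $\PP_\bi$, and put
$\xi=\theta(\alpha')-\theta(\alpha)$. By Cauchy--Schwarz, both resulting sequences lie in
$\Omega'$ with probability at least $e^{-o(L)}$. In that case the cell $\zeta$ of the first
sequence belongs to $\mathcal Z(\alpha)$, and
\begin{equation}\label{eq:incl}
 \zeta\,T_s(\omega,\xi)\subset S(\alpha')
\end{equation}
for every $\omega\in\Omega$ having the same value of $\Pi$ as the chosen past. Indeed, by (ii)
and the centrality of $u(E)$ in $U^+$, the value of $\Pi$ fixes $T_s(\omega,\xi)$ up to
$e^{o(L)}\delta$.

We have $\PP_\bi\leq\PP_\Omega$ on $\Omega$. Given $\alpha$, a value $(c,\pi)$ of $(\zeta,\Pi)$
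that occurs on $\Omega'$ has probability at most $2q\delta^{-\sqrt\eps}\PP_\Omega(\Pi=\pi)$.
Therefore
\[
 e^{-o(L)}\leq2q\delta^{-\sqrt\eps}\ \EE\,
 \#\{c\in\mathcal Z(\alpha):c\,T_s(\omega,\xi)\subset S(\alpha')\},
\]
where now $\omega\sim\PP_\Omega$, $\alpha$ and $\alpha'\sim\PP$ are independent, and $\alpha$
has the law of the future under $\PP_\Omega$. Cells have volume $\asymp\delta^{d_0}$ and
Jacobians are $e^{o(L)}$. So the function
$\Xi=\int1_{S(\alpha)T_s(\omega,\xi)}\,d\PP_\Omega(\omega)$ on $\cF$ satisfies
\[
 \EE\int_{S(\alpha')}\Xi\geq\delta^{\sqrt\eps+o(1)}V,
 \qquad\text{and hence}\qquad
 \EE\int_\cF\Xi^2\geq\delta^{2\sqrt\eps+o(1)}V
\]
by Cauchy--Schwarz. Expanding the square, we find $\alpha$ such that $S=S(\alpha)$ is non-empty
and
\[
 \int|Sg\cap S|\,d\mu_{\theta(\alpha)}(g)\geq\delta^{2\sqrt\eps+o(1)}|S|,\qquad|S|\leq\delta^\beta .
\]
If $\eps$ is small in terms of $\beta$ and $\nu$, this contradicts Lemma~\ref{lem:NC} and
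Corollary~\ref{cor:flat}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
By Lemmas~\ref{lem:markov} and~\ref{lem:full}, we can choose $\sigma,s,\Pi$ satisfying (ii) and
$h(\zeta\mid\Pi,\omega^s)\geq(d_0-\beta)\sigma$. By (ii) we may write $\tilde y_s=vqz$, where
$z$ is a function of $\Pi$, $v\in U^+$ has norm $e^{o(L)}$, and $\|q-1\|\leq e^{o(L)}\delta$.
The pair $([v]_\sigma,\Pi)$ determines $\zeta$. So
\begin{equation}\label{eq:v}
 h([v]_\sigma\mid\Pi,\omega^s)\geq(d_0-\beta)\sigma .
\end{equation}
Put $s'=s+\sigma/2$. For every $v'\in[v]_\sigma$, the point $a_{\sigma/2}v'z\Gamma$ is within
$e^{o(L)}\delta^{1/2}$ of $y_{s'}$.

Let $r\leq c_0\sigma$ and $\rho=e^{-rL}$, and let $B\subset\X$ be a ball of radius $3\rho$. We
claim that the $v'\in U^+$ of norm $e^{o(L)}$ with $a_{\sigma/2}v'z\Gamma\in B$ have measure at
most $e^{o(L)}\rho^d$. This is the thickening argument of \cite{KM96}. Cut the range of $v'$
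into $e^{o(L)}$ pieces smaller than the injectivity radius, and thicken each piece by the
$\rho$-ball of $P^-$. Conjugation by $a_{\sigma/2}$ does not enlarge that ball. Apply
\eqref{eq:mix} to Lipschitz majorants of the thickened piece and of an enlargement of $B$. The
measure in question is then at most
\[
 e^{o(L)}\rho^{d_0-d}\bigl(\rho^{d-d_0}\rho^d+\rho^{-2}\delta^{\kappa'}\bigr)
\]
with $\kappa'=\kappa'(m)>0$. This proves the claim if $c_0$ is small.

It follows that $h([v]_\sigma\mid[y_{s'}]_r,\Pi,\omega^s)\leq d_0\sigma-dr$. With \eqref{eq:v}
this gives $h([y_{s'}]_r\mid\Pi,\omega^s)\geq dr-\beta\sigma$. Finally, $(\Pi,\omega^s)$
determines $[M_{s'}]_\sigma$ by (ii) and (W3), and $\omega^{s'}$ is a function of $\omega^s$.
So $\Phi_\sigma(s',r)\geq dr-\beta\sigma$.
\end{proof}

\section{Propagation of entropy and equidistribution}\label{sec:prop}

It remains to show that entropy, averaged over scales, is never lost.

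\begin{prop}\label{prop:mono}
Let $\sigma<1/100$ and $0<r_1\leq\sigma/4$, and let $\varphi$ be a smooth probability density
supported in $[r_1,5r_1/4]$. Then $s\mapsto\int\Phi_\sigma(s,r)\varphi(r)\,dr$ is
non-decreasing on $[-1,0]$.
\end{prop}

\begin{proof}
By subdividing, it suffices to show that the integral drops by at most $O_\varphi(\tau^2)$
between $s$ and $s+\tau$, for $\tau<r_1/8$. Put $\tau'=\tau/(k+1)$ and $r_0=3r_1/4$. The
entropies below are Lipschitz functions of $r$.

\smallskip\noindent\textbf{Step 1: Several futures.}
Sample the past at time $s$ under $\PP_\Omega$, and then $k+1$ conditionally independent
futures $\alpha_0,\ldots,\alpha_k$. Let $y^{(j)}$ be the trajectory belonging to $\alpha_j$,
and put $\cC=([M_s]_\sigma,\alpha_0,\ldots,\alpha_k)$. For each cell $[M_s]_\sigma$ fix a value
$M$ that $\bar M_s$ takes on it, and put $\eta_j=M\theta(\alpha_j)\in E$.

With probability at least $1-1/L$ the past satisfies
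$\PP_\bi(\Omega\mid\text{past})\geq\PP_\bi(\Omega)/L$. The conditional law of the futures is
then at most $e^{o(L)}\PP^{\otimes(k+1)}$. By \eqref{eq:det}, therefore,
$|\det(\eta_j-\eta_0)_{j\geq1}|\geq e^{-o(L)}$ outside a $\cC$-measurable event of probability
$o(1)$. Such an event does not affect normalised entropies, and we ignore it.

Let $p\in\mathrm{GL}_n(\R)$ send $e_n,e_1,\ldots,e_k$ to $e_n-\eta_0,\ldots,e_n-\eta_k$ and fix
the other basis vectors. Then $\|p^{\pm1}\|=e^{o(L)}$. Let $\pi_0=1$, and let $\pi_j$ be the
permutation matrix exchanging $e_n$ and $e_j$. The matrix $q_j=u(\eta_j)p\pi_j$ preserves
$E\oplus\R e_n$ and fixes $e_{k+1},\ldots,e_n$. So conjugation by $a_\tau$ enlarges neither
$q_j$ nor $q_j^{-1}$, and
\begin{equation}\label{eq:flatb}
 a_\tau u(\eta_j)=h_jb_jp^{-1},\qquad b_j=\pi_ja_\tau\pi_j,\qquad\|h_j^{\pm1}\|=e^{o(L)} .
\end{equation}
The $b_j$ are diagonal, with product $1$. In the standard basis of $\fg$, the map $\Ad(b_j)$
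multiplies the $i$-th coordinate by $e^{x_{ji}\tau'L}$, where the $x_{ji}$ are integers with
$|x_{ji}|\leq k+1$ and $\sum_jx_{ji}=0$.

\smallskip\noindent\textbf{Step 2: Linearisation.}
Write $z_s\Gamma=\exp(Y)x'$, where $x'$ is the centre of $[z_s\Gamma]_{r_0}$. Let
$Y_1,\ldots,Y_d$ be the coordinates of $\Ad(p^{-1})Y$. For $\mathbf x\in\Z^d$ put
\[
 H_r(\mathbf x)=h\Bigl([z_s\Gamma]_{r_0},\ \bigl([Y_i]_{r+x_i\tau'}\bigr)_{i=1}^d\Bigm|\cC\Bigr).
\]
For $r\in[r_1,5r_1/4]$ we have $r_0<r-\tau$ and $r+\tau<2r_0<\sigma$. So, given $\cC$, the
cell $[y^{(j)}_{s+\tau}]_r$ determines $[z_s\Gamma]_{r_0}$, and inside the latter cell the
exponential map is additive up to $O(e^{-2r_0L})$. By \eqref{eq:flatb},
$[y^{(j)}_{s+\tau}]_r$ then determines the variables in $H_r(\mathbf x_j)$, where
$\mathbf x_j=(x_{ji})_i$. By (W3), $\cC$ determines $[M_{s+\tau}]_\sigma$ along the $j$-th
trajectory. In the other direction, the variables in $H_r(0)$ and $\cC$ determine
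$[y_s^{(0)}]_r$. By \eqref{eq:indep}, the futures $\alpha_1,\ldots,\alpha_k$ carry information
$o(L)$ about the past and $\alpha_0$. Therefore
\begin{equation}\label{eq:two}
 \Phi_\sigma(s+\tau,r)\geq H_r(\mathbf x_j)\quad(0\leq j\leq k),\qquad H_r(0)\geq\Phi_\sigma(s,r).
\end{equation}

\smallskip\noindent\textbf{Step 3: Convexity.}
For $S\subset S_*=\{1,\ldots,d\}$ let $G_r(S)=H_r(1_S)-H_r(0)\in[0,d\tau']$. Put
$S_{jl}=\{i:x_{ji}>l\}$. Refine the coordinates one level at a time. As conditioning decreases
entropy,
\[
 H_r(\mathbf x_j)\geq H_{r-\tau}(0)+\sum_{l=-k-1}^{k}G_{r+l\tau'}(S_{jl}),\qquad
 H_r(0)=H_{r-\tau}(0)+\sum_{l=-k-1}^{-1}G_{r+l\tau'}(S_*).
\]
After integration against $\varphi$, each $G_{r+l\tau'}$ may be replaced by $G_r$ at a cost of
$O_\varphi(\tau^2)$. Each $i$ lies in exactly $\sum_j(x_{ji}+k+1)=(k+1)^2$ of the sets
$S_{jl}$. So Shearer's inequality gives $\sum_{j,l}G_r(S_{jl})\geq(k+1)^2G_r(S_*)$. Hence
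\[
 \frac1{k+1}\sum_j\int H_r(\mathbf x_j)\varphi(r)\,dr\geq\int H_r(0)\varphi(r)\,dr-O_\varphi(\tau^2),
\]
and \eqref{eq:two} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equi}]
Let $\beta>0$ be small, and let $\sigma$ be given by Proposition~\ref{prop:growth}. Put
$r_1=4c_0\sigma/5$ and $s=-r_1/2$. By Propositions~\ref{prop:growth} and~\ref{prop:mono}, some
$r\in[r_1,5r_1/4]$ satisfies
\begin{equation}\label{eq:high}
 \Phi_\sigma(s,r)\geq dr-\beta\sigma .
\end{equation}
For a value $M$ of $M_s$ on $\Omega$, put $f_M(y)=\int f(a_{-s}u(M\theta)y)\,d\nu(\theta)$. By
(W2) and Lemma~\ref{lem:good}, the element $a_{-s}u(M(\theta-\theta'))a_s$ has norm at least
$e^{r_1L/4}$, except for a set of pairs $(\theta,\theta')$ of measure at most
$e^{-\kappa r_1L+o(L)}$. Since $\mu_\X(f)=0$, \eqref{eq:mix} gives
\[
 \|f_M\|_2^2\leq e^{-\kappa_2r_1L+o(L)},
\]
with $\kappa_2>0$ depending only on $\nu$.

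If $y$ and $M$ move by $O(e^{-r_1L})$, then $f_M(y)$ changes by at most $e^{-r_1L/2+o(L)}$. Fix
one value $M$ in each cell $[M_s]_\sigma$. By (W1), $f_M\geq e^{-o(L)}$ on the whole of
$[z_s\Gamma]_r$. So, given $[M_s]_\sigma$, there are at most $e^{(dr-\kappa_2r_1)L+o(L)}$
possible cells $[z_s\Gamma]_r$. Together with $[M_s]_\sigma$ and $\omega^s$, this cell
determines $[y_s]_r$. Thus $\Phi_\sigma(s,r)\leq dr-\kappa_2r_1$, which contradicts
\eqref{eq:high} if $\beta<4c_0\kappa_2/5$.
\end{proof}

\section{The convergence and divergence cases}\label{sec:BC}

Both cases are covered by one statement. Its proof uses truncation and second moments, as in
\cite{BHZ2,AG}.

\begin{prop}\label{prop:BC}
Let $\bt_j$ be a sequence in the cone over a compact set of non-resonant weights, with
$|\bt_j|\geq2$ and $\#\{j:|\bt_j|\leq T\}\ll T^m$. Let $0<r_j\leq|\bt_j|^B$ for some $B$, let
$\varphi\in C_c^\infty(\R^n)$ be non-negative and non-zero, and let $S_j$ be the Siegel
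transform of $\varphi(\cdot/r_j)$. Then, for $\nu$-almost every $\theta$:
\begin{enumerate}
\item if $\sum r_j^n<\infty$, then $\sum_jS_j(g_{\bt_j}u(\theta)\Gamma)<\infty$;
\item if $\sum r_j^n=\infty$ and $\inf_{i\neq j}\|\bt_i-\bt_j\|>0$, then
$\sum_{j\leq J}S_j(g_{\bt_j}u(\theta)\Gamma)\sim\bigl(\int\varphi\bigr)\sum_{j\leq J}r_j^n$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $F_j$ be the product of $S_j$ with a smooth cut-off that has bounded derivatives, equals
$1$ on $\{\hgt\leq|\bt_j|^{B'}\}$ and vanishes on $\{\hgt\geq2|\bt_j|^{B'}\}$. Take $B'$ large.
By \eqref{eq:cusp} and Borel--Cantelli, we may replace $S_j$ by $F_j$.

Linear vector fields commute with dilations. So each derivative of $S_j$ is the Siegel
transform of $\varphi'(\cdot/r_j)$ for a fixed $\varphi'$ of integral zero. The facts in
\S\ref{sub:norms} now give $\cS_{2,l}(S_j-F_j)\ll|\bt_j|^{-m-1}$ and
$\|F_j\|_\Lip\ll|\bt_j|^{O(1)}$. With $\bar F_j=F_j-\mu_\X(F_j)$, they also give
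\[
 \mu_\X(F_j)=r_j^n\textstyle\int\varphi+O(|\bt_j|^{-m-1}),\qquad
 \cS_{2,l}(\bar F_j)^2\ll v_j:=r_j^n+|\bt_j|^{-m-1}.
\]
Note that $\sum|\bt_j|^{-m-1}<\infty$. In case (1), Theorem~\ref{thm:equi} shows that
$\sum_jF_j(g_{\bt_j}u(\theta)\Gamma)$ has finite mean.

For (2), put $Z_j=\bar F_j(g_{\bt_j}u(\theta)\Gamma)$ and fix a small $\eps>0$. If
$\|\bt_i-\bt_j\|\leq\eps|\bt_j|$, apply Theorem~\ref{thm:equi} to
$\bar F_j\cdot(\bar F_i\circ g_{\bt_i}g_{\bt_j}^{-1})$, and then \eqref{eq:mix}. This gives
\begin{equation}\label{eq:near}
 |\EE Z_iZ_j|\ll e^{-\kappa\|\bt_i-\bt_j\|}\sqrt{v_iv_j}+e^{-\eps|\bt_j|}.
\end{equation}
If $|\bt_i|\leq\eps|\bt_j|$, then $Z_i$ varies by $O(e^{-2\eps|\bt_j|})$ on each cylinder of
length $\lfloor\sqrt\eps|\bt_j|\rfloor$. Applying Theorem~\ref{thm:equi} to $\bar F_j$ on each
of these $e^{O(\sqrt\eps|\bt_j|)}$ cylinders, we obtain
\begin{equation}\label{eq:far}
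 |\EE Z_iZ_j|\ll e^{-\eps|\bt_j|}.
\end{equation}

Cut each shell $\{2^a\leq|\bt|<2^{a+1}\}$ into boundedly many pieces of diameter at most
$\eps2^a$, and group the indices $j\leq J$ accordingly. By \eqref{eq:near} and separation, the
second moments of the sums over the groups add up to $O(\sum_{j\leq J}v_j+1)$. Each group
satisfies the hypothesis of \eqref{eq:far}, in one order or the other, with all but boundedly
many groups. For the remaining pairs of groups we use Cauchy--Schwarz. Thus
\[
 \EE\Bigl(\sum_{j\leq J}Z_j\Bigr)^2\ll m_J+1,\qquad m_J=\sum_{j\leq J}\mu_\X(F_j)\to\infty .
\]
For each integer $b$ take the first and the last $J$, if any, with $b^2\leq m_J<(b+1)^2$. Along
these $J$ we have $\sum_{j\leq J}Z_j=o(m_J)$ almost surely, by Chebyshev's inequality and
Borel--Cantelli. Since $F_j\geq0$, the same then holds for all $J$.
\end{proof}

\section{Proof of the counting theorems}\label{sec:count}

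For $Q>1$ and $z_1,\ldots,z_m\in(0,1)$, put $r=(Qz_1\cdots z_m)^{1/n}$ and $t_i=\log(r/z_i)$.
The Dani correspondence is the identity
\begin{equation}\label{eq:dani}
 g_\bt u(\theta)(p,q)=r\Bigl(\frac{p_1+q\theta_1}{z_1},\ldots,\frac{p_m+q\theta_m}{z_m},\frac qQ\Bigr).
\end{equation}
Note that $t_i+|\bt|=\log(Q/z_i)$.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Fix $\tau>1$. Define $r_j$ and $\bt_j$ from $Q=\tau^j$ and $z_i=\psi_i(\tau^j)$, so that
$r_j^n=\tau^j\psi(\tau^j)$. We claim that, for each $\varphi$ as in
Proposition~\ref{prop:BC} and almost every $\theta$,
\begin{equation}\label{eq:claim}
 \sum_{j\leq J}S_j(g_{\bt_j}u(\theta)\Gamma)=\Bigl(\int\varphi+o(1)\Bigr)\sum_{j\leq J}r_j^n+O(1).
\end{equation}
Fix a large $B$. It suffices to prove this for each of the following three classes of indices,
and we may discard finitely many $j$.

\smallskip\noindent\textbf{Case 1: $j^{-2}\leq r_j^n\leq j^B$.}
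Here $\bt_j=(j\log\tau)\bw(\tau^j)+O(\log j)$. As non-resonance is an open condition, these
vectors lie in the cone over a compact set of non-resonant weights. They are separated, because
$\log(\tau^j/\psi_1(\tau^j))$ grows by at least $\log\tau$ at each step. So
Proposition~\ref{prop:BC} applies.

\smallskip\noindent\textbf{Case 2: $r_j^n<j^{-2}$.}
Raise all $z_i$ to a common power in $(0,1)$, chosen so that $r_j^n$ becomes $j^{-2}$. This does
not change the weight. Replace $\varphi$ by a bump function that is at least $\max\varphi$ on a
centred cube containing the support of $\varphi$. By \eqref{eq:dani} the terms do not decrease,
and by Proposition~\ref{prop:BC}(1) their sum is finite.

\smallskip\noindent\textbf{Case 3: $r_j^n>j^B$.}
Here $\bt_j\in[0,\infty)^m$. By \eqref{eq:cusp} and Borel--Cantelli, for almost every $\theta$
and all large $j$ the lattice $g_{\bt_j}u(\theta)\Z^n$ has a fundamental domain of diameter at
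most $j^C$, with $C$ independent of $B$. Comparing with a Riemann sum, the $j$-th term is
$r_j^n(\int\varphi+O(j^C/r_j))$. This suffices when $B>nC$, and \eqref{eq:claim} is proved.

\smallskip
Let $\tau^J\leq T<\tau^{J+1}$. If $\varphi\leq1_{[-1,1]^m\times(1/\tau,1]}$, then by
monotonicity the left side of \eqref{eq:claim} is at most $\cN_T(\theta,\Psi)$. If
$\varphi\geq1_{[-1,1]^m\times[1,\tau]}$, then it is at least $\cN_T(\theta,\Psi)-O(1)$.
Monotonicity also gives
\[
 (1-\tau^{-1})\sum_{j\leq J}r_j^n-O(1)\leq\sum_{q\leq T}\psi(q)\leq(\tau-1)\sum_{j\leq J}r_j^n+O(1).
\]
Part (1) follows. In the divergent case, let $\varphi$ approach these two indicator functions.
We find that all limit points of $\cN_T(\theta,\Psi)/\sum_{q\leq T}\psi(q)$ lie in
$[2^m/\tau,2^m\tau]$. Letting $\tau\to1$ along a sequence proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gal}]
Put $V_j=2^j\psi(2^j)$, so that $\sum j^{m-1}V_j=\infty$. This remains true if we replace
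$\psi(q)$ by $\min(\psi(q),1/q)$ and then discard the $j$ with $V_j<j^{-m-1}$. Fix a small
$\eps>0$. For each remaining large $j$ and all integers $l_1,\ldots,l_{m-1}$ within $\eps j$ of
$j/m$, take
\[
 Q=2^j,\qquad z_i=2^{-l_i}\quad(i<m),\qquad z_m=\psi(2^j)/(z_1\cdots z_{m-1}).
\]
The resulting vectors $\bt$ have directions close to $(1/m,\ldots,1/m)$, which is non-resonant.
They are separated: this is clear for fixed $j$, and $n|\bt|=\log(2^{mj}/\psi(2^j))$ grows by at
least $m\log2$ with $j$. The sum of the corresponding $r^n$ is $\gg\sum j^{m-1}V_j=\infty$.
Apply Proposition~\ref{prop:BC}(2) with $\varphi$ supported in $[-1,1]^m\times[1/2,1]$. By
\eqref{eq:dani}, for almost every $\theta$ and infinitely many $j$ there is
$q\in[2^{j-1},2^j]$ with $\prod_i\dist(q\theta_i,\Z)\leq\psi(2^j)\leq\psi(q)$.
\end{proof}

\end{document}
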